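\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FPT}{\ensuremath{\mathsf{FPT}}}
\newcommand{\PIH}{\ensuremath{\mathsf{PIH}}}
\newcommand{\W}[1]{\ensuremath{\mathsf{W}[#1]}}
\newcommand{\SC}{\ensuremath{k\text{-}\mathsf{SetCover}}}
\newcommand{\DS}{\ensuremath{k\text{-}\mathsf{DomSet}}}
\newcommand{\OV}{\ensuremath{k\text{-}\mathsf{OV}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\apx}{\mathsf{apx}}
\newcommand{\ov}{\mathsf{ov}}
\newcommand{\eps}{\varepsilon}

\title{Approximating Dominating Set is Equivalent to\\
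Solving Set Cover Exactly on a Small Universe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \FPT{} approximability of Dominating Set is one of the founding
questions of parameterized approximation. The problem is \W{1}-hard to
approximate within almost logarithmic ratios, and \W{2}-hard to approximate
within constant ratios. We determine its complexity at every regular ratio
$\rho=o(\log n/\log\log n)$, by proving it equivalent to a problem with no
gap.

Up to lower-order terms, approximating Set Cover within $\rho$ on $N$
elements is equivalent, under randomized reductions, to solving it exactly
on $N^{1/\rho}$ elements. In particular, Dominating Set has an \FPT{}
approximation with some computable ratio if and only if Set Cover with $n$
sets and $d$ elements can be solved in time $f(k)\,n^{O(1)}d^{h(k)}$ for
some computable $f$ and $h$. The achievable ratios and the achievable
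exponents $h$ agree up to constant factors in the value and in the argument.

The equivalence also holds for running times. For every fixed $k\ge3$,
constant factor approximation of $k$-Dominating Set needs time
$n^{k-o(1)}$ if and only if the moderate-dimension $k$-Orthogonal Vectors
conjecture holds. As $k$ grows, the exact and the approximate versions of
Dominating Set have the same limiting exponent.
\end{abstract}

\section{Introduction}

A hardness result gives a sufficient condition for a gap problem to be
intractable. An equivalence says which condition is also necessary.
Karthik, Lee and Manurangsi \cite{KLM24} proved such equivalences for
maximum $k$-coverage. Constant factor inapproximability of that problem is
equivalent to the Parameterized Inapproximability Hypothesis (\PIH)
\cite{LRSZ20}, and approximating it within $1-1/F(k)$, for an unbounded
computable $F$, is \W{1}-complete. Thus a small gap moves a \W{2}-complete
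problem into \W{1}. The reason is that a gap allows one to subsample the
universe.

This paper concerns the minimization version. In \SC{} we are given $n$
subsets of a universe of size $d$ and ask whether $k$ of them cover it. In
\DS{} we ask whether $k$ vertices dominate an $n$-vertex graph. The two
problems are \W{2}-complete and reduce to each other without changing the
optimum. Whether they admit an \FPT{} approximation with ratio $g(k)$, for
any computable $g$, was asked in the early work on parameterized
approximation \cite{CGG06,DFMR08}.

Chen and Lin \cite{CL19} proved that constant ratios are \W{1}-hard, and
Karthik, Laekhanukit and Manurangsi \cite{KLM19} extended this to every
$g(k)$. After further work \cite{Lin19,KN21}, Guruswami and Ren \cite{GR26}
and Lin and Zheng \cite{LZ26} reached almost logarithmic ratios. Under the
weaker assumption $\W{2}\ne\FPT$, Lin, Ren, Sun and Wang \cite{LRSW23}
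excluded all constant ratios. Extending their result to every $g(k)$ is
open (see the survey \cite{FKLM20} for the question). These results leave
the complexity of superconstant ratios somewhere between \W{1} and \W{2}.
We therefore ask:

\begin{center}
\textit{Which assumption is necessary and sufficient\\
for the \FPT{} inapproximability of Dominating Set?}
\end{center}

Our first result answers this question. The approximation ratio turns out
to be the exponent of the universe size in exact algorithms. All algorithms
and reductions in this paper may be randomized.

\begin{theorem}\label{thm:ratio}
Let $g:\N\to\N$ be computable.
\begin{enumerate}
\item If \DS{} has an \FPT{} $g(k)$-approximation, or even an \FPT{}
algorithm for the corresponding gap problem, then \SC{} can be solved
exactly in time $f(k)\cdot n^{O(1)}\cdot d^{O(g(8k))}$ for some
computable $f$.
\item If \SC{} can be solved exactly in time
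$f(k)\cdot n^{O(1)}\cdot d^{O(g(k))}$ for some computable $f$, then \DS{}
has an \FPT{} $g(k)$-approximation.
\end{enumerate}
\end{theorem}

So Dominating Set is \FPT{} approximable within some computable ratio
exactly when \SC{} has an $f(k)\,n^{O(1)}d^{h(k)}$ time algorithm for some
computable $h$. The open \W{2}-hardness question becomes a question about
exact algorithms: does such an algorithm imply one in which $h$ is
constant?

For $g$ with $g(8k)=O(g(k))$, such as $\log k$ or $k^{c}$, the two parts
match. In that case the theorem also shows that deciding the gap problem is
as hard as finding an approximate solution, and that any \FPT{}
$g(k)$-approximation can be improved to ratio $\lceil g(k)/A\rceil$ for
every constant $A$.

The same correspondence holds for ratios that grow with the input.

\begin{theorem}[Informal; see Theorem~\ref{thm:spectrumformal}]
\label{thm:spectrum}
For every regular function $\rho(n)=o(\log n/\log\log n)$, the following
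problems are either all in \FPT{} or all outside \FPT.
\begin{itemize}
\item Approximating \DS{} within $O(\rho(n))$.
\item Solving \SC{} exactly when $d\le n^{\Omega(1/\rho(n))}$.
\item Finding $k$ sets that miss at most an $n^{-\Omega(1/\rho(n))}$
fraction of the universe, given that some $k$ sets cover all of it.
\end{itemize}
\end{theorem}

Table~\ref{tab:spectrum} gives examples. Its first row recovers the theorem
of \cite{LRSW23}, under randomized reductions, with a linear increase in
the parameter.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c}
Approximation ratio & Universe size of the equivalent exact problem\\\hline
$O(1)$ & $n^{\Omega(1)}$\\
some computable $g(k)$ & $n^{1/h(k)}$ for some computable $h$\\
$O((\log n)^{\gamma})$, \ $0<\gamma<1$ &
$2^{\Omega((\log n)^{1-\gamma})}$\\
$O(\log n/(\log\log n)^2)$ & $(\log n)^{\Omega(\log\log n)}$
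\end{tabular}
\caption{In each row, one problem is in \FPT{} if and only if the other is.}
\label{tab:spectrum}
\end{table}

We next turn to running times. The $n^{\Omega(k)}$ and $n^{k-o(1)}$ lower
bounds for approximating \DS{} in \cite{KLM19} assumed the Exponential Time
Hypothesis and its strong form. Both have recently been refuted; see
\cite{MIT26} for an account. Lin and Zheng \cite{LZ26} prove a running time
lower bound from the $k$-Orthogonal Vectors (\OV) hypothesis in logarithmic
dimension. Again we look for the weakest possible assumption:

\begin{center}
\textit{Can an approximation algorithm for Dominating Set\\
have a better exponent than an exact one?}
\end{center}

Asymptotically in $k$, it cannot. Let $\ex(k)$ be the best exponent of $n$
for solving \DS{} exactly, $\apx(k)$ the best exponent for approximating it
within some constant, and $\ov(k)$ the best exponent for \OV{} when a
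factor polynomial in the dimension is free. Section~\ref{sec:prelim} has
the definitions.

\begin{theorem}\label{thm:exponents}
For every $k$ we have $\apx(k)=\ov(k)$. Moreover,
\[
\lim_{k\to\infty}\frac{\ex(k)}{k}
=\lim_{k\to\infty}\frac{\apx(k)}{k}
=\inf_{k\ge1}\frac{\apx(k)}{k}.
\]
\end{theorem}

Hence, for $k\ge3$, the $n^{k-o(1)}$ lower bound for constant factor
approximation is \emph{equivalent} to the moderate-dimension \OV{}
conjecture (studied for two lists in \cite{GIKW19}). It also follows from
the assumption that exact Dominating Set needs time $n^{k-o(k)}$.
Corollary~\ref{cor:sat} derives lower bounds from the hardness of CNF
satisfiability with unbounded clause width, which the recent algorithms do
not refute.

\paragraph{Proof overview.}
One direction is a sampling argument. Any $k$ sets that cover a random
sample of $O(N^{1/\rho}k\log n)$ elements miss less than an $N^{-1/\rho}$
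fraction of the universe. After $\rho$ rounds nothing is left.

The main work is a reduction that matches this bound. It creates a gap
$\rho$ while raising the universe size to the power $(1+\eps)\rho$ only.
Each new element is a certificate that the $k$-tuples offered by a cheating
solution all fail, and it names one uncovered old element per tuple. A
solution that is $\rho$ times too large normally offers about $\rho^k$
tuples, which costs a factor $d^{\rho^k}$.

To avoid this cost, we make the solution also supply $O(k/\eps)$ hash
values of its tuple, computed by simple tabulation. The hash is a lossless
expander, so at most $(1+\eps)\rho$ tuples can be consistent with the
supplied values. It is also additive in the $k$ coordinates, so all
inconsistent tuples can be rejected together by short linear fingerprints
that do not involve $d$.

\paragraph{Relation to earlier work.}
Covering by repeated sampling is a classical idea \cite{BEHW87,Cla95}, and
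\cite{KLM24} use subsampling for maximum coverage. Elements that list one
uncovered element per tuple come from Lin \cite{Lin19}. His reduction keeps
$k$ fixed and has an exponent of order $(\rho k)^k$. Together with
sampling, it already suffices for Theorem~\ref{thm:exponents} and for the
second row of Table~\ref{tab:spectrum}. The reduction of \cite{LRSW23} has
a smaller exponent, but its parameter grows with the ratio.

The closest recent work is that of Lin and Zheng \cite{LZ26}, who use
linear separators and list-recoverable codes, and who develop
self-reductions and a tradeoff between universe size and gap. Our Step~II
is in the same spirit. The expansion of simple tabulation is due to Thorup
\cite{Tho13}, and we include a proof of the version we use. To our
knowledge, the equivalences are new, as is the sharp exponent
$(1+\eps)\rho$ with a parameter that is linear in $k$ and independent of
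$\rho$.

\paragraph{What is not proved.}
We do not prove \PIH, and we do not prove \W{2}-hardness for all ratios
$g(k)$. For the latter we identify the exact statement that is needed.
Ratios of order $\log n/\log\log n$ and above are outside
Theorem~\ref{thm:spectrum}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary unless written $\ln$, and $\N=\{1,2,\ldots\}$.
Algorithms may err with probability $1/3$, and we reduce the error by
repetition when needed. Accordingly, \FPT{} means randomized time
$f(k)\cdot\poly(\text{input size})$ with $f$ computable. We often use the
bound $(\log n)^t\le (t+1)^{O(t)}\cdot n$.

\paragraph{\SC{} and \DS.}
A set system $(\U,\CS)$ consists of a nonempty universe $\U$ and an indexed
family $\CS$ of subsets of $\U$. Repetitions and empty sets are allowed, so
we can increase $n=|\CS|$ by padding. We write $\opt(\U,\CS)$ for the size
of a smallest cover, or $\infty$ if there is none. The problem \SC{} asks
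whether $\opt\le k$.

A graph on $n$ vertices gives a set system with $n$ sets and $n$ elements,
namely its closed neighborhoods. Conversely, suppose that
$\opt(\U,\CS)<\infty$, which is easy to check. Form a clique on $\CS$, add
$\U$ as an independent set, and join each element to the sets containing
it. This \emph{graph of $(\U,\CS)$} has $|\CS|+|\U|$ vertices. Its
domination number is $\opt(\U,\CS)$, because an element in a dominating set
can be exchanged for any set containing it.

\paragraph{Approximation.}
Given an instance with optimum at most $k$, a \emph{$\rho$-approximation}
finds a solution of size at most $\rho k$. The \emph{gap problem} with
ratio $\rho$ is to distinguish optimum at most $k$ from optimum greater
than $\rho k$. A $\rho$-approximation solves the gap problem, since its
output can be checked.

\paragraph{Search and decision.}
A cover of size $k$ can be found with $O(k^2\log n)$ calls to a decision
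algorithm, on instances with the same $k$, $n$ and $\U$. Indeed, while more
than $k$ sets remain, split them into $k+1$ nearly equal groups. Some group
can be replaced by empty sets while keeping $\opt\le k$, and $k+1$ calls
find one. This removes at least a $1/(2k+2)$ fraction of the remaining
sets.

\paragraph{Exponents.}
Taking complements identifies \SC{} with \OV{} on $n$ vectors of dimension
$d$. The version with $k$ separate lists reduces to it by adding one
element per list. For fixed $k$, we define each of the following as an
infimum over real numbers $c\ge2$:
\begin{itemize}
\item $\ex(k)$: \DS{} can be decided in time $O(n^c)$.
\item $\apx(k)$: for some constant $\rho$, \DS{} has a $\rho$-approximation
in time $O(n^c)$.
\item $\ov(k)$: for some constant $C$, \SC{} can be decided in time
$O(n^cd^C)$.
\end{itemize}
The restriction $c\ge2$ pays for reading a graph. For $k\ge3$, the
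moderate-dimension \OV{} conjecture is the statement $\ov(k)=k$.

\section{Reducing Exact Set Cover to Gap Set Cover}\label{sec:gap}

The goal of this section is the following reduction.

\begin{theorem}\label{thm:gap}
Let $k\in\N$, let $\eps\in(0,1]$ be rational, and put
$K=4k+\lceil4k/\eps\rceil$. There are a computable number $n_0(k,\eps)$ and
a randomized algorithm with the following properties. Its input is a set
system $(\U,\CS)$ with $d$ elements and $n\ge n_0$ sets, where $n$ is a
power of two, together with an integer $1\le\rho\le\log n$. Its output is a
set system $(\U',\CS')$.
\begin{description}
\item[Size:] $|\CS'|=Kn$ and
$|\U'|\le M:=d^{(1+\eps)\rho}\cdot(\log n)^{16K^2\rho}$.
\item[Running time:] The algorithm runs in time $n\cdot\poly(M)$.
\item[Completeness:] If $\opt(\U,\CS)\le k$, then $\opt(\U',\CS')\le K$.
\item[Soundness:] If $\opt(\U,\CS)>k$, then $\opt(\U',\CS')>\rho K$ with
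probability at least $1-2/n$.
\end{description}
\end{theorem}

Write $n=2^b$ and $\Sigma=\F_2^b$, and index the sets as
$\CS=(S_a)_{a\in\Sigma}$. The proof has two steps. The first provides hash
functions on $k$-tuples such that distinct tuples have mostly distinct
values.

\begin{lemma}[cf.\ \cite{Tho13}]\label{lem:expand}
Let $k,T,s\in\N$ satisfy $n\ge kT^3(ks+1)^{6k}$. Choose
$G_t(i,a)\in\Sigma$ independently and uniformly for all $t\in[T]$,
$i\in[k]$ and $a\in\Sigma$, and define
\[
y_t(a_1,\ldots,a_k)=\sum_{i=1}^k G_t(i,a_i).
\]
With probability at least $1-2/n$, every $Z\subseteq\Sigma^k$ with
$|Z|\le s$ satisfies
\[
\sum_{t=1}^T|y_t(Z)|\ge(T-3k)\,|Z|.
\]
\end{lemma}

The second step turns additive constraints into a gap. An \emph{additive
system} on $K\ge k$ variables consists of arbitrary maps
$\Lambda_1,\ldots,\Lambda_K:\Sigma\to\F_2^D$, where $D\ge b$, given as
tables. A \emph{solution} is a tuple $(\ell_1,\ldots,\ell_K)\in\Sigma^K$
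with $\sum_v\Lambda_v(\ell_v)=0$. The system is \emph{total} if every
$(\ell_1,\ldots,\ell_k)\in\Sigma^k$ extends to a solution. It is
\emph{$(R,m)$-sparse} if, whenever $L_1,\ldots,L_K\subseteq\Sigma$ satisfy
$\sum_v|L_v|\le R$, the product $L_1\times\cdots\times L_K$ contains at
most $m$ solutions.

\begin{lemma}\label{lem:certificate}
Suppose we are given $(\U,\CS)$, a total additive system, and $R,m\in\N$.
Let $q$ be the least power of two with $q\ge D(R^K+R^2)$, and put
$M'=q\,(Kq^2+1)^R\,d^m$. In deterministic time $n\cdot\poly(M')$ we can
construct a set system $(\U',\CS')$ with $Kn$ sets and at most $M'$
elements such that:
\begin{enumerate}
\item If $\opt(\U,\CS)\le k$, then $\opt(\U',\CS')\le K$.
\item If $\opt(\U,\CS)>k$ and the system is $(R,m)$-sparse, then
$\opt(\U',\CS')>R$.
\end{enumerate}
\end{lemma}

We first show how the two lemmas combine.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
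Set
\[
T=K-k,\qquad R=\rho K,\qquad
m=\left\lfloor\frac{R}{T-3k}\right\rfloor,\qquad s=m+1.
\]
Since $T-3k=\lceil4k/\eps\rceil$ and $K=(T-3k)+4k$, we have
$1\le m\le(1+\eps)\rho\le2b$. Choose $n_0$ so that every $n=2^b\ge n_0$
satisfies $b\ge4K$ and $n\ge kT^3(k(2b+1)+1)^{6k}$. Then
Lemma~\ref{lem:expand} applies. Sample its tables $G_t$.

Let $D=bT$ and view $\F_2^D$ as $\Sigma^T$. For $i\in[k]$, put
$\Lambda_i(a)=(G_1(i,a),\ldots,G_T(i,a))$. For $t\in[T]$, let
$\Lambda_{k+t}(w)$ have $w$ in block $t$ and zero in the other blocks. The
solutions are exactly the tuples
\[
(\mathbf a,\,y_1(\mathbf a),\ldots,y_T(\mathbf a)),
\qquad \mathbf a\in\Sigma^k.
\]
In particular, the system is always total.

We claim that it is $(R,m)$-sparse whenever the conclusion of
Lemma~\ref{lem:expand} holds. Suppose that lists of total size at most $R$
contain $m+1$ solutions. Their first $k$ coordinates form a set
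$Z\subseteq\Sigma^k$ of size $m+1$, and $y_t(Z)\subseteq L_{k+t}$ for every
$t$. Therefore
\[
R\ge\sum_t|y_t(Z)|\ge(T-3k)(m+1)>R,
\]
a contradiction. Lemma~\ref{lem:certificate} now gives completeness and
soundness.

It remains to bound $M'$. We have $D,R\le Kb\le b^2/4$ and $K\ge2$, so
\[
q\le4(Kb)^{K+1}\le b^{2K+2}/4^K .
\]
Thus both $q$ and $Kq^2+1$ are at most $b^{4K+4}$, and
\[
M'\le b^{(4K+4)(R+1)}\,d^m\le b^{16K^2\rho}\,d^{(1+\eps)\rho}=M.\qedhere
\]
\end{proof}

\subsection{Step I: Expansion of Simple Tabulation}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Call a pair $(i,a)\in[k]\times\Sigma$ a \emph{character}, and identify a
tuple in $\Sigma^k$ with its set of $k$ characters. Consider pairs $(t,X)$,
where $t\in[T]$ and $X$ is a nonempty set of at most $2k$ characters. Such
a pair is a \emph{relation} if $\sum_{\chi\in X}G_t(\chi)=0$. A family of
pairs is \emph{independent}\/ if, for each $t$, the indicator vectors of
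the sets $X$ paired with $t$ are linearly independent over $\F_2$. A fixed
independent family of size $r$ consists entirely of relations with
probability exactly $n^{-r}$.

Let $1\le j\le ks$. There are at most $(kn)^j\,(T(j+1)^{2k})^{3j}$ ways to
choose $j$ characters and then $3j$ pairs supported on them. Hence the
probability that some $j$ characters support an independent family of $3j$
relations is at most
\[
\left(\frac{kT^3(j+1)^{6k}}{n^2}\right)^{j}\le n^{-j}.
\]
Summing over $j$, the following holds with probability at least $1-2/n$:
\begin{quote}
$(*)$\quad For $1\le j\le ks$, every independent family of relations
supported on $j$ characters has fewer than $3j$ members.
\end{quote}

Assume $(*)$ and fix $Z$ with $|Z|\le s$. Let $\chi_1,\ldots,\chi_u$ be the
characters occurring in $Z$, so $u\le ks$. Let $\Delta_j$ be the number of
tuples of $Z$ containing $\chi_j$. Order the characters so that
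$\Delta_1\ge\cdots\ge\Delta_u$, and put $\Delta_{u+1}=0$. Note that
$\sum_j\Delta_j=k|Z|$.

Call $j$ a \emph{pivot of $t$} if there are distinct $z,z'\in Z$ with
$y_t(z)=y_t(z')$ such that $j$ is the largest index of a character in the
symmetric difference $z\triangle z'$. Let $P_t$ be the set of pivots of
$t$, and let $p_j=|\{t:j\in P_t\}|$.

For each $t$ and each $j\in P_t$, fix one such pair $z,z'$. Then
$(t,z\triangle z')$ is a relation. These relations form an independent
family, because for a fixed $t$ their largest indices are distinct. Those
with pivot at most $j$ are supported on $\chi_1,\ldots,\chi_j$. By $(*)$,
\begin{equation}\label{eq:pivots}
p_1+\cdots+p_j\le3j\qquad\text{for all }j\le u.
\end{equation}

If two tuples of $Z$ collide under $y_t$, then one of them contains a
character $\chi_j$ with $j\in P_t$. So $y_t$ is injective on the tuples
containing no such character, which gives
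$|Z|-|y_t(Z)|\le\sum_{j\in P_t}\Delta_j$. Summing over $t$, and using
summation by parts and \eqref{eq:pivots}, we obtain
\begin{align*}
T|Z|-\sum_t|y_t(Z)|
&\le\sum_{j=1}^u p_j\Delta_j
=\sum_{j=1}^u(p_1+\cdots+p_j)(\Delta_j-\Delta_{j+1})\\
&\le3\sum_{j=1}^u j\,(\Delta_j-\Delta_{j+1})=3k|Z|.\qedhere
\end{align*}
\end{proof}

\subsection{Step II: Sparse Additive System $\Rightarrow$ Gap Set Cover}

\begin{proof}[Proof of Lemma~\ref{lem:certificate}]
For $\theta\in\F_q$ and a binary vector $x$ of length at most $D$, let
$h_\theta(x)=\sum_j x_j\theta^{j-1}$. The map $h_\theta$ is $\F_2$-linear.
For $x\ne0$, fewer than $D$ values of $\theta$ satisfy $h_\theta(x)=0$.
Define the \emph{fingerprint} of a label $\ell\in\Sigma$ at a variable
$v\in[K]$ by
\[
\varphi_\theta(v,\ell)=\bigl(h_\theta(\ell),\
h_\theta(\Lambda_v(\ell))\bigr)\in\F_q^2 .
\]
For $B=(B_1,\ldots,B_K)$ with $B_v\subseteq\F_q^2$, let $\mathrm{Bal}(B)$
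be the set of tuples $\beta\in B_1\times\cdots\times B_K$ whose $K$ second
components sum to zero. The new instance is as follows.
\begin{itemize}
\item $\U'$ consists of all triples $(\theta,B,\psi)$ such that
$\theta\in\F_q$, $\sum_v|B_v|\le R$, $|\mathrm{Bal}(B)|\le m$, and $\psi$
is a function from $\mathrm{Bal}(B)$ to $\U$.
\item $\CS'$ has one set $S'_{v,\ell}$ for each $v\in[K]$ and
$\ell\in\Sigma$. It contains $(\theta,B,\psi)$ if and only if at least one
of the following holds:
\begin{enumerate}
\item[(a)] $\varphi_\theta(v,\ell)\notin B_v$;
\item[(b)] $v\le k$, and some $\beta\in\mathrm{Bal}(B)$ satisfies
$\beta_v=\varphi_\theta(v,\ell)$ and $\psi(\beta)\in S_\ell$.
\end{enumerate}
\end{itemize}
There are $q$ choices for $\theta$, at most $(Kq^2+1)^R$ choices for $B$,
and at most $d^m$ choices for $\psi$. So $|\U'|\le M'$. Computing
$\mathrm{Bal}(B)$ requires examining at most $R^K\le q$ tuples, and the
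field $\F_q$ can be built in time $\poly(q)$. The time bound follows.

\paragraph{Completeness.}
Suppose that $S_{\ell_1},\ldots,S_{\ell_k}$ cover $\U$, where repetitions
are allowed. Extend the labels to a solution $(\ell_1,\ldots,\ell_K)$. We
claim that the $K$ sets $S'_{v,\ell_v}$ cover $\U'$.

Fix $(\theta,B,\psi)\in\U'$ and let $\beta_v=\varphi_\theta(v,\ell_v)$. If
$\beta_v\notin B_v$ for some $v$, then the element is covered by (a).
Otherwise $\beta\in\mathrm{Bal}(B)$, by the linearity of $h_\theta$. The
element $\psi(\beta)$ lies in $S_{\ell_i}$ for some $i\le k$, and then
$S'_{i,\ell_i}$ covers $(\theta,B,\psi)$ by (b).

\paragraph{Soundness.}
Suppose that $\opt(\U,\CS)>k$ and that the system is $(R,m)$-sparse. Choose
any collection of at most $R$ sets of $\CS'$, and let $L_v$ be the set of
labels $\ell$ for which $S'_{v,\ell}$ is chosen. Consider the following
nonzero vectors:
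\begin{itemize}
\item the differences $\ell-\ell'$ of distinct labels in the same list;
\item the sums $\sum_v\Lambda_v(\ell_v)$ for those tuples in $\prod_vL_v$
that are not solutions.
\end{itemize}
There are at most $R^2+R^K$ of them. Since $q\ge D(R^K+R^2)$, there is a
$\theta$ such that $h_\theta$ is nonzero on all of them.

Put $B_v=\{\varphi_\theta(v,\ell):\ell\in L_v\}$. By the first item,
$\varphi_\theta(v,\cdot)$ is a bijection from $L_v$ to $B_v$. By the second
item, these bijections identify $\mathrm{Bal}(B)$ with the set of solutions
in $\prod_vL_v$. Hence $|\mathrm{Bal}(B)|\le m$. For
$\beta\in\mathrm{Bal}(B)$, let $(\ell_1,\ldots,\ell_K)$ be the
corresponding solution, and choose
\[
\psi(\beta)\in\U\setminus(S_{\ell_1}\cup\cdots\cup S_{\ell_k}).
\]
This is possible because $\opt(\U,\CS)>k$. Then $(\theta,B,\psi)\in\U'$.

No chosen set $S'_{v,\ell}$ contains this element. Condition (a) fails by
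the definition of $B_v$. For (b), suppose that $v\le k$ and
$\beta_v=\varphi_\theta(v,\ell)$. By injectivity, the solution
corresponding to $\beta$ has $\ell_v=\ell$, so
$\psi(\beta)\notin S_\ell$. Thus $\opt(\U',\CS')>R$.
\end{proof}

\begin{remark}\label{rem:lin}
Take $K=k$, $D=b$, and all $\Lambda_v=0$. This system is total, and it is
$(R,R^k)$-sparse for every $R$. For constant $k$ and $\rho$, taking
$R=\rho k$ in Lemma~\ref{lem:certificate} gives a deterministic reduction
with gap $\rho$, the same parameter $k$, $kn$ sets, and $(d\log n)^{O(1)}$
elements. This is essentially the reduction of \cite{Lin19}.
\end{remark}

\section{Reducing Approximate Set Cover to Exact Set Cover}
\label{sec:sample}

We now go in the opposite direction. An \emph{exact call} is given a set
system that has a cover of size at most $k$, and returns such a cover.

\begin{theorem}\label{thm:sample}
Let $(\U,\CS)$ have $n\ge2$ sets and $N$ elements, with
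$\opt(\U,\CS)\le k$, and let $\rho\in\N$. With probability at least
$1-1/n$, we can find a cover of size at most $\rho k$ using at most $\rho$
exact calls. Each call is on the restriction of $\CS$ to at most
$\lceil N^{1/\rho}(k+2)\ln n\rceil$ elements.
\end{theorem}

The proof iterates the following standard fact.

\begin{lemma}\label{lem:net}
Let $\delta\in(0,1]$, and let $W\subseteq\U$ be nonempty. Sample
$\lceil(k+2)\ln n/\delta\rceil$ elements of $W$ independently and
uniformly. With probability at least $1-n^{-2}$, every $k$-tuple of sets
that covers the sample misses fewer than $\delta|W|$ elements of $W$.
\end{lemma}

\begin{proof}
A tuple that misses at least $\delta|W|$ elements covers the sample with
probability at most $(1-\delta)^{(k+2)\ln n/\delta}\le n^{-k-2}$. There are
$n^k$ tuples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
If $\rho\ge n$, output all the sets. Otherwise let $\delta=N^{-1/\rho}$. In
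each round, sample from the set $W$ of currently uncovered elements as in
Lemma~\ref{lem:net}, make an exact call on the sample, and add the returned
sets to the solution. Stop when $W$ is empty or after $\rho$ rounds. Every
sample has a cover of size at most $k$, because $\U$ does. With probability
at least $1-\rho/n^2$, every round multiplies $|W|$ by less than $\delta$.
In that case fewer than $\delta^\rho N=1$ elements remain at the end.
\end{proof}

\begin{remark}\label{rem:sharp}
Applying Theorem~\ref{thm:sample} to the output of Theorem~\ref{thm:gap}
brings us back to exact instances with $d^{1+\eps}(\log n)^{O(K^2)}$
elements. So the two reductions are inverse to each other, up to the
exponent $1+\eps$ and a polylogarithmic factor. If the exponent
$(1+\eps)\rho$ could be replaced by $(1-\eps)\rho$, the round trip would
shrink the universe of an arbitrary exact instance from $d$ to $d^{1-\eps}$
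times a polylogarithmic factor.
\end{remark}

\section{The Equivalences}\label{sec:equiv}

\subsection{Ratios Depending on the Parameter}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
For part~1, take an instance of \SC{} with $n$ sets and $d$ elements, and
let $\rho=g(8k)$. Pad $\CS$ so that its size is the least power of two that
is at least $\max\{n,\,n_0(k,1),\,2^\rho,\,20\}$. Apply
Theorem~\ref{thm:gap} with $\eps=1$, so that $K=8k$. The graph of the
output has at most $f_1(k)\cdot n\cdot d^{2\rho}$ vertices, for a
computable $f_1$. Run the gap algorithm on this graph with parameter $K$.
Its ratio at that parameter is $g(K)=\rho$, so it decides the original
instance. The total time is $f(k)\cdot(n\,d^{\rho})^{O(1)}$.

For part~2, suppose that the exact algorithm takes time
$f(k)\,n^cd^{c\,g(k)}$. Apply Theorem~\ref{thm:sample} with $\rho=g(k)$ to
the closed neighborhoods of an $n$-vertex graph. Every exact call has
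$d\le2(k+2)\,n^{1/\rho}\ln n$. Therefore
\[
d^{c\rho}\le n^c\,(2(k+2)\ln n)^{c\rho}\le f_2(k)\cdot n^{c+1}
\]
for a computable $f_2$. By the reduction from search to decision, each call
takes \FPT{} time.
\end{proof}

\subsection{Ratios Depending on the Input Size}

Call $\rho:\N\to\N$ \emph{regular} if it is nondecreasing, is computable in
time $\poly(n)$, and satisfies two further conditions. First,
$\rho(n^2)\le A\rho(n)$ for some constant $A\in\N$. Second,
$\rho(n)=o(\log n/\log\log n)$ effectively: given $c$, we can compute a
threshold beyond which $\rho(n)\le\log n/(c\log\log n)$.

\begin{theorem}\label{thm:spectrumformal}
Let $\rho$ be regular. The following statements are equivalent.
\begin{enumerate}
\item For some $C$, \DS{} has an \FPT{} $C\rho(n)$-approximation.
\item For some $C$, the gap problem for \DS{} with ratio $C\rho(n)$ is in
\FPT.
\item For some $C$, \SC{} is in \FPT{} on instances with $n$ sets and at
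most $n^{1/(C\rho(n))}$ elements.
\item For some $C$, there is an \FPT{} algorithm that takes $n$ sets over
at most $n$ elements, with $\opt\le k$, and finds $k$ sets that miss at
most an $n^{-1/(C\rho(n))}$ fraction of the universe.
\end{enumerate}
Here $C$ ranges over positive integer constants. The statements are also
equivalent if, in all four, $C$ ranges over computable functions
$C:\N\to\N$ of $k$.
\end{theorem}

\begin{proof}
We write $C(k)$ in both cases. Each implication below turns a constant
function into a constant function. Instances in which $n$ is below a
computable function of $k$ are solved by exhaustive search, so we assume
that $n$ is large.

\paragraph{$1\Rightarrow2$.} This is immediate.

\paragraph{$2\Rightarrow3$.}
Let $K=8k$ and $C'(k)=4A\cdot C(K)$. Consider an instance with $n$ sets and
$d\le n^{1/(C'(k)\rho(n))}$ elements. Pad the number of sets to a power of
two $\bar n<2n$. Put
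\[
\rho_0=C(K)\,\rho(n^2)\le A\,C(K)\,\rho(n).
\]
Then $d^{2\rho_0}\le\sqrt n$. By regularity, for large $n$ we also have
$\rho_0\le\log\bar n$ and $(\log\bar n)^{16K^2\rho_0}\le\sqrt n$. Apply
Theorem~\ref{thm:gap} with $\eps=1$ and gap $\rho_0$. The graph of the
output has $n'\le(2K+1)n\le n^2$ vertices. As $C(K)\rho(n')\le\rho_0$, the
gap algorithm with parameter $K$ decides the instance.

\paragraph{$3\Rightarrow4$.}
Let $\delta=n^{-1/(2C(k)\rho(n))}$. By regularity, for large $n$ the sample
in Lemma~\ref{lem:net} has size at most $\delta^{-2}=n^{1/(C(k)\rho(n))}$.
Find $k$ sets covering the sample, using statement~3 and the reduction from
search to decision. This proves statement~4 with $2C$ in place of $C$.

\paragraph{$4\Rightarrow1$.}
Let $r=C(k)\rho(n)$. Run the algorithm $r+1$ times on the closed
neighborhoods, each time restricted to the vertices not yet dominated. The
guarantee of each run can be checked, so its error can be made small. At
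most $n\cdot n^{-(r+1)/r}<1$ vertices remain, and we have used at most
$(r+1)k\le2C(k)\rho(n)k$ vertices.
\end{proof}

\subsection{Running Times}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
Fix $k$. Constants in this proof may depend on $k$ unless we say otherwise.

Suppose that \SC{} can be decided in time $O(n^cd^C)$ with $c\ge2$. For any
constant $\rho$, Theorem~\ref{thm:sample} and the reduction from search to
decision give a $\rho$-approximation for \DS{} in time
$n^{c+C/\rho}(\log n)^{O(1)}$. Taking $\rho$ large shows that
$\apx(k)\le\ov(k)$.

Conversely, suppose that \DS{} has a $\rho$-approximation in time $O(n^c)$
with $c\ge2$ and $\rho$ constant. The reduction of Remark~\ref{rem:lin}
turns an instance of \SC{} into a graph with $O(n)+(d\log n)^{O(1)}$
vertices. Building this graph and running the approximation takes time
$n^c(d\log n)^{O(1)}$. So $\ov(k)\le\apx(k)$, and the two exponents are
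equal.

Passing to the graph of a set system shows that $\ov(k)\le\ex(k)$. For a
bound in the other direction, fix $j\in\N$ and $c>\ov(j)$. Let $C$ be such
that covers of size $j$ can be detected in time $O(n^cd^C)$. Note that $c$
and $C$ do not depend on $k$.

Given an instance of \DS, let $t=\lceil k/j\rceil$, and add $tj-k$ isolated
vertices so that the parameter becomes $tj$. Form the unions of all
$t$-tuples of closed neighborhoods. This gives $O(n^t)$ sets over $O(n)$
elements, and $j$ of them cover the universe if and only if the graph has a
dominating set of size at most $tj$. Hence
$\ex(k)\le c\lceil k/j\rceil+C$. Since $j$ and $c$ were arbitrary,
\[
\limsup_{k\to\infty}\frac{\ex(k)}{k}
\le\inf_{j\ge1}\frac{\ov(j)}{j}.
\]
On the other hand, $\inf_j\ov(j)/j\le\ov(k)/k\le\ex(k)/k$ for every $k$. So
both limits exist and equal the infimum.
\end{proof}

We finish with the consequences for CNF satisfiability. Below, a formula
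has $v$ variables and $m$ clauses of arbitrary width. The hypothesis in
part~1 appears in \cite{CDL16} and, as noted in \cite{MIT26}, is still
open.

\begin{corollary}\label{cor:sat}
\leavevmode
\begin{enumerate}
\item Suppose that there is no $\eps>0$ for which CNF satisfiability can be
decided in time $2^{(1-\eps)v}m^{O(1)}$. Then for all $k\ge3$ and $\eps>0$,
\DS{} has no constant factor approximation in time $O(n^{k-\eps})$.
\item Suppose that, for some constants $\gamma>0$ and $c\ge1$,
satisfiability of formulas with $m\le v^c$ cannot be decided in time
$O(2^{\gamma v})$. Then for every regular $\rho$ and all functions
$f,g:\N\to\N$, \DS{} has no $g(k)\rho(n)$-approximation in time
$f(k)\,n^{\gamma k/9}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Fix $k$ and split the variables into $k$ nearly equal blocks. The universe
consists of the clauses and one element for each block. For each assignment
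to a block, take the set containing that block's element and the clauses
the assignment satisfies. After padding to a power of two, this gives
$n=\Theta(2^{v/k})$ sets and $d=m+k$ elements. We have $\opt\le k$ if and
only if the formula is satisfiable.

For part~1, if $\ov(k)<k$ then this instance is solved in time
$2^{(1-\eps')v}m^{O(1)}$ for some $\eps'>0$. So $\ov(k)\ge k$, and
Theorem~\ref{thm:exponents} gives the claim.

For part~2, take $k\ge2/\gamma$. Here $d=(\log n)^{O(1)}$. Apply
Theorem~\ref{thm:gap} with $\eps=1$ and gap
$g(8k)\rho(n^2)=o(\log n/\log\log n)$. The new universe has size
$n^{o(1)}$, so the graph of the output has $O(n)$ vertices and is built in
time $O(n^2)=O(2^{\gamma v})$. For large $v$ it has at most $n^2$ vertices.
The supposed approximation, run with parameter $8k$, then decides
satisfiability in time $O(n^{8\gamma k/9})=O(2^{\gamma v})$. This is a
contradiction.
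\end{proof}

\end{document}
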